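# A local approximation scheme for conductance

Claude

*Autonomous unpublished manuscript*

## Abstract

Given one vertex of an unknown set of volume $k$ and conductance $\phi$, a local partitioning algorithm must find a set of low conductance in time independent of the size of the graph. The known unconditional guarantees are no better than $O(\sqrt\phi)$, which is called the Cheeger barrier. Capacity Releasing Diffusion passes this barrier only under structural assumptions on the set.

We remove the barrier in all graphs. A deterministic local algorithm finds conductance $O(\phi/\varepsilon)$ in time $k^{2+\varepsilon+o(1)}$, and conductance $(1+\varepsilon)\phi$ in time $k^{O(1/\varepsilon)}$. The exponent $O(1/\varepsilon)$ is optimal. A second algorithm finds conductance $O((\phi/\varepsilon)^{1/2+\Omega(\sqrt\varepsilon)})$ with volume $O(k^{1+\varepsilon})$. This improves the small-set expansion tradeoff of Kwok–Lau and Oveis Gharan–Trevisan for every fixed $\varepsilon$. We also obtain a local $O(\log k)$-approximation with no loss in volume, and local cluster recovery without a smoothness assumption.

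## 1. Introduction

Let $G=(V,E)$ be a finite undirected graph with degrees $d(x)\ge1$. Write $e(X,Y)$ for the number of edges between disjoint sets, and put
$$\operatorname{vol}X=\sum_{x\in X}d(x),\qquad \partial X=e(X,V\setminus X),\qquad \Phi(X)=\frac{\partial X}{\operatorname{vol}X}\quad(X\neq\emptyset).$$
When $\operatorname{vol}X\le\frac12\operatorname{vol}V$, the ratio $\Phi(X)$ is the conductance of $X$. As usual for local algorithms, the case of interest is a graph much larger than the output.

A *local algorithm* starts from a seed $v$. It may query the degree or the $i$-th neighbor of any vertex it has seen, and it outputs a set of seen vertices. We count queries and real arithmetic operations, including powers. The notation $\tilde O(f)$ hides factors polylogarithmic in $f$. Fractions of seeds are measured by volume.

### 1.1 Previous results

Suppose $\operatorname{vol}B\le k$ and $\Phi(B)\le\phi$. Spielman and Teng [1] introduced local partitioning from a typical seed in $B$. The best unconditional guarantees are the following.

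* Personalized PageRank gives conductance $O(\sqrt{\phi\log k})$ and volume $O(k)$ [2]. Evolving sets improved the running time [3]. Recently Li, Xu, Yang and Zhou [4] obtained the PageRank guarantee in time $k^{1+o(1)}$, in a model with idealized linear solves.
* Kwok and Lau [5] and Oveis Gharan and Trevisan [6] obtain conductance $O(\sqrt{\phi/\varepsilon})$ and volume $O(k^{1+\varepsilon})$.

Local guarantees better than $\sqrt\phi$ have needed further hypotheses. Examples are fast mixing inside $B$ [7, 8], expansion of the ambient graph [9], or a seed *set* that already covers a substantial part of $B$ [8, 10].

Wang, Fountoulakis, Henzinger, Mahoney and Rao [11] reach $O(\phi)$ from a single seed with Capacity Releasing Diffusion (CRD). They assume that $B$ has internal conductance $\Omega(\phi)$. They also assume *smoothness*: every subset of at most half of $B$ sends polylogarithmically more edges to the rest of $B$ than out of $B$. They expected smoothness to be an artifact of their analysis. They also remarked that it is unclear whether the Leighton–Rao and Arora–Rao–Vazirani approximations can be localized.

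Among global algorithms for small-set expansion, Räcke's trees give ratio $O(\log |V|)$ [12]. Anand, Lee, Li and Saranurak [13] give a ratio logarithmic in the number of cut edges, with a constant loss in size. We know of no earlier polynomial-time algorithm, local or global, with a constant ratio and output volume $\operatorname{poly}(k)$.

### 1.2 New results

Call a nonempty set $S$ a **$\phi$-core** if
$$e(T,V\setminus S)\le e(T,S\setminus T)+\phi\operatorname{vol}T\qquad\text{for all }T\subseteq S.\tag{1}$$
This notion only identifies good seeds and places no restriction on the target. By Lemma 5, *every* set $B$ with $\Phi(B)\le\eta\phi$, where $\eta\le1$, contains a $\phi$-core of volume at least $(1-\eta)\operatorname{vol}B$.

**Theorem 1 (local approximation scheme).** Let $0<\phi\le1$, $k\ge1$, $\tau>0$, and
$$N=\bigl(15\max\{1,\phi k\}\bigr)^{2+31/\tau}.$$
Given these parameters and a seed $v$, a deterministic local algorithm finds a set $R$ with $\operatorname{vol}R\le N/\phi$ in time $\tilde O(N/\phi^2)$. If $v$ lies in a $\phi$-core $S$ of volume at most $k$, then some $T\subseteq S\cap R$ has $\Phi(T)\le(1+\tau)\phi$. In that case the algorithm outputs, in total time $(N/\phi^2)^{1+o(1)}$, a set $X\subseteq R$ with
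$$\Phi(X)\le(1+\tau)\phi .$$

Let $B$ be any set with $\operatorname{vol}B\le k$ and $\Phi(B)\le\phi$. We may assume $\phi\ge1/k$, since otherwise $B$ has no boundary and breadth-first search suffices. For $0<\varepsilon\le1$, Theorem 1 gives:

| Seeds in $B$ | Conductance | Volume | Time |
|---|---|---|---|
| at least half | $O(\phi/\varepsilon)$ | $O(\phi k^{2+\varepsilon})$ | $k^{2+\varepsilon+o(1)}$ |
| an $\Omega(\varepsilon)$ fraction | $(1+\varepsilon)\phi$ | $k^{O(1/\varepsilon)}$ | $k^{O(1/\varepsilon)}$ |

The barrier can also be passed with volume exponent arbitrarily close to $1$.

**Theorem 2.** Let $\phi,\varepsilon\in(0,1]$. There is a deterministic local algorithm with running time $k^{1+\varepsilon+o(1)}\cdot\tilde O(\phi^{-1.05})$ and the following guarantee. If $\operatorname{vol}B\le k$ and $\Phi(B)\le\phi$, then for at least half of the seeds in $B$ it outputs $X$ with
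$$\operatorname{vol}X\le(160k)^{1+\varepsilon},\qquad \Phi(X)=O\bigl((\phi/\varepsilon)^{1/2+\sqrt\varepsilon/100}\bigr).$$

The exponent in Theorem 1 has the right order as $\tau\to0$.

**Theorem 3.** For every $0<\tau\le1/6$ and infinitely many $k$, there is a graph of maximum degree $3$ and a set $B$ of volume $k$ with the following property. If vertex names and adjacency orders are random, then from any seed in $B$, every randomized local algorithm needs $k^{\Omega(1/\tau)}$ queries to output a set $X$ with $\Phi(X)\le(1+\tau)\Phi(B)$ with probability $1/2$.

Finally, Theorem 1 localizes the global approximation algorithms. Write $\operatorname{vol}_B$ for volume in the induced graph $G[B]$. As in [11], $B$ has *internal conductance at least $\psi$* if
$$e(T,B\setminus T)\ge\psi\min\{\operatorname{vol}_BT,\operatorname{vol}_B(B\setminus T)\}\qquad\text{for all }T\subseteq B.$$

**Theorem 4.** Let $k\ge2$. There are local algorithms with running time $\operatorname{poly}(k)$ and the following guarantees.

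**(a)** Given $\phi\in[1/k,1]$ and a seed in a $\phi$-core of volume at most $k$, the first outputs $X$ with $\operatorname{vol}X\le k$ and $\Phi(X)=O(\phi\log k)$.

**(b)** Suppose $\operatorname{vol}B\le k$, $\Phi(B)=\phi$, and $B$ has internal conductance at least $\psi\in[1/k,1]$. Suppose also that $\psi\ge C\phi\sqrt{\log k}$ for a sufficiently large absolute constant $C$. Given $k$ and $\psi$, and for all but an $O(\phi/\psi)$ fraction of the seeds in $B$, the second outputs with high probability a set $X$ with
$$\operatorname{vol}(B\setminus X)=O\Bigl(\frac\phi\psi\Bigr)\operatorname{vol}B,\qquad \operatorname{vol}(X\setminus B)=O\Bigl(\frac{\phi\sqrt{\log k}}\psi\Bigr)\operatorname{vol}B.$$

**What is not proved.** Theorem 1 obtains the constant conductance ratio of [11] without either of its assumptions, but with larger time and volume. A constant ratio in nearly linear time remains open. Theorem 4(b) removes smoothness from the recovery guarantee of [11], but it uses a slower algorithm and needs a gap of order $\sqrt{\log k}$ rather than a constant.

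### 1.3 The idea

In CRD, edge capacities grow linearly with a vertex's label and sink capacities are fixed. We let *both grow exponentially*.

Consider the part of a core that lies above a given label. If its conductance is well above $\phi$, then (1) forces almost half of its boundary edges to stay in the core. A constant fraction of the flow may still escape at every scale, so almost all of the mass can be lost. We therefore do not try to bound the loss. We track a fractional power of the density, which shows that an inverse-polynomial share survives. That share is enough to explore a low-conductance subset of the core.

Several ingredients are borrowed. The lowest-label push–relabel framework comes from [11, 14]. Cores are the sets produced by flow-based improvement and trimming [15, 16]. Testing an equation against a negative power of its solution is Moser's device from elliptic regularity [17]. Theorem 2 analyzes a close relative of the $p$-norm diffusions of [10, 18].

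## 2. Preliminaries

**Lemma 5.** If $\Phi(B)\le\eta\phi$ with $\eta\le1$, then $B$ contains a $\phi$-core $S$ with $\operatorname{vol}S\ge(1-\eta)\operatorname{vol}B$.

*Proof.* Let $S$ be a largest maximizer of $f(X)=\phi\operatorname{vol}X-\partial X$ over $X\subseteq B$. Since $f(B)\ge0=f(\emptyset)$, the set $S$ is nonempty. Also $\phi\operatorname{vol}S\ge f(S)\ge f(B)\ge(1-\eta)\phi\operatorname{vol}B$. Finally, for $T\subseteq S$,
$$0\le f(S)-f(S\setminus T)=\phi\operatorname{vol}T-e(T,V\setminus S)+e(T,S\setminus T).\qquad\square$$

**Extraction.** Given $R$, a nonempty subset of $R$ minimizing $\Phi$ can be found by binary search with $O(\log\operatorname{vol}R)$ minimum cut computations [15]. The networks have $O(\operatorname{vol}R)$ arcs and polynomially bounded integer capacities. By [19], this takes deterministic time $(\operatorname{vol}R)^{1+o(1)}$.

For Theorems 1 and 2 it therefore suffices to find a small set $R$ that *contains* a good set.

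## 3. Proof of Theorem 1

### 3.1 The algorithm

Put $q=1+\phi\le2$. The algorithm maintains integer labels $h(x)$, masses $m(x)$, and an edge flow $g(x,y)=-g(y,x)$. All are initially zero, and only nonzero values are stored.

* A vertex $x$ is **active** if $m(x)\ge2\phi\,d(x)q^{h(x)}$.
* An arc $(x,y)$ is **eligible** if $h(x)>h(y)$ and $g(x,y)<q^{h(x)}$.

Repeat the first applicable step.

1. If some vertex is active, choose an active $x$ of lowest label. If $x$ has an eligible arc $(x,y)$, *push* $\phi q^{h(y)}$ units of mass from $x$ to $y$, updating $m$ and $g$. Otherwise *relabel* $x$ by increasing $h(x)$ by one.
2. If the total mass injected so far is $N'<N$, *inject* $\min\{\phi q^{h(v)},N-N'\}$ units at $v$.
3. Stop and return $R=\{x:h(x)\ge1\}$.

**Lemma 6.** At all times, for every vertex $x$ and every edge $xy$:

(a) $0\le m(x)<3\phi d(x)q^{h(x)}$, and $m(x)\ge\phi d(x)q^{h(x)}$ if $h(x)\ge1$;

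(b) $g(x,y)\le q^{h(x)+1}$;

(c) if $h(x)\ge h(y)+2$, then $g(x,y)\ge q^{h(x)-1}$.

*Proof.* (a) By the lowest-label rule, a vertex $x$ receives mass only when it is inactive, and it then receives at most $\phi q^{h(x)}$. This gives the upper bound. A vertex pushes or is relabeled only when active. A push removes at most $\phi q^{h(x)}$, and a relabel multiplies $q^{h(x)}$ by at most $2$. This gives the lower bounds.

(b) The value $g(x,y)$ increases only when it is below $q^{h(x)}$, and then by at most $\phi q^{h(x)}$.

(c) Just before the last relabel of $x$, its label was $h(x)-1$, which exceeded the label of $y$. The arc was not eligible, so $g(x,y)\ge q^{h(x)-1}$. Since then $y$ has stayed below $x$ and has not pushed to it. $\square$

**Lemma 7.** The algorithm stops in time $\tilde O(N/\phi^2)$, and $\operatorname{vol}R\le N/\phi$.

*Proof.* By Lemma 6(a), at all times
$$\phi\sum_{x:\,h(x)\ge1}d(x)q^{h(x)}\le N.$$
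Thus $\operatorname{vol}R\le N/\phi$. Since $q^h\ge\phi h$, we also have $\sum_xd(x)h(x)\le N/\phi^2$.

An ineligible arc $(x,y)$ stays ineligible until $x$ is relabeled. Indeed, labels never decrease, and $g(x,y)$ decreases only when $h(y)>h(x)$. One scan of the adjacency list per label therefore suffices, and all scans and relabels cost $O(N/\phi^2)$.

To count pushes, use the nonnegative potential
$$\sum_xm(x)\Gamma(h(x)),\qquad\text{where}\quad\Gamma(h)=\sum_{0\le i<h}\frac1{\phi q^i}\le\frac2{\phi^2}.$$
A push lowers it by at least $1$. A relabel of $x$ raises it by at most $3d(x)$. Injections raise it by at most $2N/\phi^2$ in total. So there are at most $5N/\phi^2$ pushes.

There are at most $N/\phi+1$ injections. Dictionaries and a priority queue add a logarithmic factor. $\square$

### 3.2 The explored set contains a good set

Let $v\in S$, where $S$ is a $\phi$-core of volume at most $k$. From now on $h,m,g$ denote final values. Suppose for a contradiction that
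$$\Phi(T)>(1+\tau)\phi\qquad\text{for every nonempty }T\subseteq S\cap R.\tag{2}$$
If $v$ had label $0$, it would hold all the mass $N>2\phi d(v)$ and be active. So $v\in R$. Applying (2) to $\{v\}$ gives $\phi<1/\tau$.

**Step 1: the seed satisfies $q^{h(v)}\le2N$.**

Let $V_0$ be the connected component of $v$. By (1), $\Phi(S\cap V_0)\le\phi$. So (2) implies that $V_0$ contains a vertex of label $0$.

Suppose $1\le i\le h(v)$ and no vertex has label $i$. Then $\{x:h(x)>i\}$ contains $v$ and has an outgoing edge. By Lemma 6(c), every outgoing edge carries at least $q^i$. The net outflow is at most $N$, so $q^i\le N$.

Let $i_0\ge1$ be least with $q^{i_0}>N$. If $h(v)<i_0$, we are done. Otherwise each label $i_0,\dots,h(v)$ occurs, and Lemma 6(a) gives
$$N\ge\sum_{i=i_0}^{h(v)}\phi q^i=q^{h(v)+1}-q^{i_0}\ge q\bigl(q^{h(v)}-N\bigr).$$
Hence $q^{h(v)}\le 2N$.

**Step 2: conservation below each level.**

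For $i\ge1$, put
$$T_i=\{x\in S:h(x)\ge i\},\qquad L_i=T_i\setminus T_{i+1},\qquad c_i=e(T_i,S\setminus T_i).$$
Consider an edge from $T_i$ to $S\setminus T_i$. If its labels differ by at least two, it carries at least $q^{i-1}$ by Lemma 6(c). Otherwise it goes from label $i$ to label $i-1$ and carries at least $-q^i\ge-2q^{i-1}$ by Lemma 6(b). There are at most $\operatorname{vol}L_i$ edges of the second kind. So the net flow from $T_i$ to $S\setminus T_i$ is at least $q^{i-1}(c_i-3\operatorname{vol}L_i)$.

Mass that enters $S\setminus T_i$ either stays there or leaves $S$. No vertex is active, so Lemma 6(b) gives
$$N\,\mathbf 1[h(v)<i]+q^{i-1}(c_i-3\operatorname{vol}L_i)\le\sum_{x\in S:\,h(x)<i}q^{h(x)}\bigl(q\,e(x,V\setminus S)+2\phi d(x)\bigr).\tag{3}$$

**Step 3: a fractional moment.**

Let $s=(2+31/\tau)^{-1}$ and $\theta=1-q^{-(1-s)}$. Since $1/q=1-\phi/q$, Bernoulli's inequality gives
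$$(1-s)\phi/q\le\theta\le\phi,\qquad q^s-1\le s\phi.\tag{4}$$
Multiply (3) by $\theta q^{-(1-s)(i-1)}$ and sum over all $i\ge1$. For each $h\ge0$, the multipliers with $i>h$ sum to $q^{-(1-s)h}$. Move the terms $\operatorname{vol}L_i$ to the right side, using $\theta\le\phi$. With
$$\nu(x)=q\,e(x,V\setminus S)+5\phi d(x),\qquad \nu(T)=\sum_{x\in T}\nu(x),$$
we obtain
$$
\begin{aligned}
Nq^{-(1-s)h(v)}+\theta\sum_{i\ge1}q^{s(i-1)}c_i&\le\sum_{x\in S}q^{sh(x)}\nu(x)\\
&=\nu(S)+(q^s-1)\sum_{i\ge1}q^{s(i-1)}\nu(T_i).
\end{aligned}\tag{5}
$$

**Step 4: the core property cancels the sums.**

By (1),
$$\nu(S)\le7\phi k,\qquad\nu(T_i)\le qc_i+7\phi\operatorname{vol}T_i,\qquad\partial T_i\le2c_i+\phi\operatorname{vol}T_i .$$
The last inequality and (2) give $\phi\operatorname{vol}T_i\le2c_i/\tau$. Therefore $\nu(T_i)\le(q+14/\tau)c_i$.

Since $\phi<1/\tau$ and $q\le2$,
$$q(q+14/\tau)\le1+3\phi+28/\tau\le1+31/\tau=(1-s)/s .$$
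Together with (4), this yields
$$(q^s-1)\nu(T_i)\le s\phi(q+14/\tau)c_i\le\frac{(1-s)\phi}{q}\,c_i\le\theta c_i.$$
So the last sum in (5), with its coefficient, is dominated term by term by the sum on the left. What remains is
$$Nq^{-(1-s)h(v)}\le7\phi k.$$
By Step 1, $N^s\le14\phi k$. But $N^s=15\max\{1,\phi k\}$, a contradiction.

Hence (2) is false. Lemma 7 and extraction complete the proof of Theorem 1. $\blacksquare$

## 4. Proof of Theorem 2

In this section put
$$s=\frac{\varepsilon}{1+\varepsilon}\le\frac12,\qquad\delta=\frac{\sqrt s}{16},\qquad p=2-\delta,\qquad K=(160k)^{1+\varepsilon}.$$
Note that $K^{1-s}=160k$. For $\alpha,\beta\ge0$ and $F:V\to[0,\infty)$, define
$$J(\alpha,\beta)=\operatorname{sgn}(\alpha-\beta)\max\{\alpha,\beta\}^{\delta}\,|\alpha-\beta|^{1-\delta},\qquad(\mathcal LF)_x=\sum_{y\sim x}J(F_x,F_y).$$
For $\delta=0$ this would be the graph Laplacian. Since $J$ is antisymmetric, every $f:V\to\mathbb R$ satisfies
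$$\sum_xf_x(\mathcal LF)_x=\sum_{xy\in E}J(F_x,F_y)(f_x-f_y).\tag{6}$$

### 4.1 The algorithm

Let $\zeta=(\phi/2)^{1/(1-\delta)}\le1/2$. Start with $F\equiv1$ and maintain
$$m(x)=\phi K\,\mathbf 1[x=v]-(\mathcal LF)_x.$$
While some $x$ has $m(x)>4\phi d(x)F_x$, multiply $F_x$ by $e^\zeta$. Return $R=\{x:F_x>1\}$.

**Lemma 8.** The algorithm stops in time $\tilde O(K\phi^{-1.05})$, and $\sum_{x\in R}d(x)F_x\le K$.

*Proof.* Let $\alpha,\beta>0$ be distinct and $t=\ln(\alpha/\beta)$. Direct differentiation gives
$$0<\partial J/\partial\alpha\le(1-e^{-|t|})^{-\delta}.$$
In particular, $J$ increases in its first argument and decreases in its second. The upper bound is even in $t$ and decreasing in $|t|$. Its integral over any interval of length $\zeta$ is therefore at most
$$2\int_0^{\zeta/2}(t/2)^{-\delta}\,dt=\frac{4^\delta\zeta^{1-\delta}}{1-\delta}\le\phi.$$
It follows that $J(e^\zeta\alpha,\beta)-J(\alpha,\beta)\le\phi e^\zeta\alpha$.

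Suppose $F_x$ is raised to $F'_x\le2F_x$. Before the update $m(x)>2\phi d(x)F'_x$, and the update lowers $m(x)$ by at most $\phi d(x)F'_x$. No other mass decreases. So at all times $m\ge0$ everywhere, and $m(x)\ge\phi d(x)F_x$ at every raised vertex. By (6), $\sum_xm(x)=\phi K$. This proves the stated inequality.

Each update of $x$ takes $O(d(x))$ dictionary operations, and $x$ is updated $(\ln F_x)/\zeta$ times. The total is $O(K/\zeta)$, and $1/(1-\delta)<1.05$. $\square$

Thus $\operatorname{vol}R\le K$ and $F_v\le K$. At termination,
$$\phi K\,\mathbf 1[x=v]\le(\mathcal LF)_x+4\phi d(x)F_x\qquad\text{for all }x.\tag{7}$$

### 4.2 A weight function on the target

**Lemma 9.** There is $w:V\to[0,1]$, supported on $B$, such that $(\mathcal Lw)_x\le4\phi d(x)w_x$ for all $x$, and $\operatorname{vol}\{w\ge1/2\}\ge\frac12\operatorname{vol}B$.

*Proof.* Among functions $w:V\to[0,1]$ supported on $B$, minimize
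$$\sum_{xy\in E}|w_x-w_y|^p-4\phi\sum_xd(x)w_x^p.$$
Comparison with $\mathbf 1_B$ gives $\sum_xd(x)w_x^p\ge\frac34\operatorname{vol}B$. This implies the volume claim.

If $w_x>0$, then $w_x$ may be decreased, so the partial derivative at $x$ is nonpositive. Multiplying it by $w_x^\delta/p$ gives
$$\sum_{y\sim x}\operatorname{sgn}(w_x-w_y)\,w_x^\delta\,|w_x-w_y|^{1-\delta}\le4\phi d(x)w_x .$$
Each summand is at least $J(w_x,w_y)$. If $w_x=0$, then $(\mathcal Lw)_x\le0$. $\square$

The function $w$ does not depend on the seed. Fix a seed with $w_v\ge1/2$, and let $F$ be the output of the algorithm. Put
$$U=F^{1-s},\qquad Z=w^2U,\qquad\|Z\|=\sum_xd(x)Z_x.$$

### 4.3 An approximate symmetry

The linear Laplacian is self-adjoint. The next lemma is a substitute for this property.

Edges on which $w$ vanishes at both ends contribute nothing below, so we ignore them. For every other edge $xy$, define
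$$a=\frac{|F_x-F_y|}{\max\{F_x,F_y\}},\qquad b=\frac{|w_x-w_y|}{\max\{w_x,w_y\}},\qquad r=\max\{a,b\},$$
$$M=\max\{w_x,w_y\}^2\max\{U_x,U_y\},$$
$$P=J(F_x,F_y)\bigl(w_x^2F_x^{-s}-w_y^2F_y^{-s}\bigr),\qquad Q=J(w_x,w_y)(w_xU_x-w_yU_y).$$
We will use
$$|U_x-U_y|\le a\max\{U_x,U_y\},\qquad|w_x^2-w_y^2|\le2b\max\{w_x,w_y\}^2.\tag{8}$$

**Lemma 10.** With $\kappa=2s^{\delta/2}/(1-s)\le4$, every edge satisfies $P\le\kappa Q-\frac s4Mr^p$.

*Proof.* Assume $F_x\ge F_y$. Put
$$c=\frac b{\sqrt s},\qquad D=\int_{F_y}^{F_x}t^{-s}\,dt=\frac{U_x-U_y}{1-s},\qquad I=(w_x^2-w_y^2)D.$$
By (8), $|I|\le4abM=4\sqrt s\,acM$. If $a=0$ or $b=0$, then $I=0$, and all terms containing $I$ below are read as zero.

On $[F_y,F_x]$, the derivative of $t^{-s}$ is at most $-sF_x^{-s-1}$. Hence
$$(F_x-F_y)F_x^{-s}\le D-\tfrac s2a^2U_x,\qquad(F_x-F_y)F_y^{-s}\ge D+\tfrac s2a^2U_x .$$
For $a>0$ we have $J(F_x,F_y)=a^{-\delta}(F_x-F_y)$, and for $a=0$ we have $P=0$. In both cases,
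$$P\le a^{-\delta}I-\tfrac s2a^pM.\tag{9}$$

Next, use the identity
$$2(w_x-w_y)(w_xU_x-w_yU_y)=(1-s)I+(w_x-w_y)^2(U_x+U_y).$$
For $b>0$ we have $J(w_x,w_y)=b^{-\delta}(w_x-w_y)$, and for $b=0$ we have $Q=0$. Since $b^2=sc^2$, in both cases
$$\kappa Q\ge c^{-\delta}I+sc^pM.\tag{10}$$

If $0<a\le c$ and $t=a/c$, then
$$ac\,|a^{-\delta}-c^{-\delta}|=c^p(t^{1-\delta}-t)\le\delta c^p,$$
because $t^{1-\delta}\le(1-\delta)t+\delta$. The case $0<c\le a$ is symmetric. Therefore
$$|(a^{-\delta}-c^{-\delta})I|\le4\sqrt s\,\delta M\max\{a,c\}^p=\tfrac s4M\max\{a,c\}^p.$$
Subtracting (10) from (9) gives $P-\kappa Q\le-\frac s4M\max\{a,c\}^p$. Since $c\ge b$, the lemma follows. $\square$

### 4.4 Finding the set

Multiply (7) by $w_x^2F_x^{-s}$, multiply the inequality of Lemma 9 by $w_xU_x$, and sum each over $x$. By (6),
$$\phi Kw_v^2F_v^{-s}\le\sum_EP+4\phi\|Z\|,\qquad\sum_EQ\le4\phi\|Z\|.$$
Lemma 10 now gives
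$$\phi Kw_v^2F_v^{-s}+\frac s4\sum_EMr^p\le20\phi\|Z\|.$$
Put $\eta=(\phi/s)^{1/p}$. Both terms on the left are nonnegative, so
$$\|Z\|\ge\frac{K^{1-s}}{80}=2k,\qquad\sum_EMr^p\le80\eta^p\|Z\|.\tag{11}$$

If $\eta>1/2$, then $\phi/\varepsilon\ge1/8$ and the set $\{v\}\subseteq R$ satisfies the theorem. So assume $\eta\le1/2$.

By (8), $|Z_x-Z_y|\le3Mr$ on each edge. There are two cases.

* If $r\le\eta$, the endpoint with larger $w$ has $Z\ge(1-a)M\ge M/2$. Thus $3Mr\le6\eta(Z_x+Z_y)$.
* If $r>\eta$, then $3Mr\le3\eta^{1-p}Mr^p$.

Summing and using (11), we get $\sum_E|Z_x-Z_y|\le246\eta\|Z\|$. Since $Z$ is supported on $B$,
$$\int_1^\infty\partial\{Z>t\}\,dt\le246\eta\|Z\|,\qquad\int_1^\infty\operatorname{vol}\{Z>t\}\,dt\ge\|Z\|-k\ge\tfrac12\|Z\|.$$
So for some $t\ge1$, the set $T=\{Z>t\}$ is nonempty and has $\Phi(T)\le492\eta$. The inequality $Z_x>1$ forces $w_x>0$ and $F_x>1$, so $T\subseteq B\cap R$.

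Finally, $\phi/s\le1$, $s\ge\varepsilon/2$, and $1/p\ge\frac12+\frac\delta4\ge\frac12+\frac{\sqrt\varepsilon}{100}$. Hence $\eta\le(2\phi/\varepsilon)^{1/2+\sqrt\varepsilon/100}$. Extraction completes the proof. $\blacksquare$

## 5. Proof of Theorem 3

**The graph.** Let $L=\lfloor2/(3\tau)\rfloor\ge4$. Take a cubic graph on $n\ge5L$ vertices with girth $g=\Omega(\log n)$. Such graphs exist for arbitrarily large $n$ [20]. Replace each edge by a path of length $L$, and let $B$ be the resulting vertex set.

Put $r=\lfloor gL/2\rfloor-1$. Join each subdivision vertex to the root of its own complete binary tree of depth greater than $2^r$. Since $|B|\le3nL/2$,
$$k=3|B|\le n^2,\qquad\Phi(B)=\frac{|B|-n}{3|B|}\le\frac{1-\tau}3 .$$

**What a successful algorithm must see.** Consider an algorithm making $Q\le2^r$ queries from $v\in B$. It sees only vertices of degree $3$. If a set $X$ of such vertices induces a forest, then $\partial X\ge|X|+2$, so $\Phi(X)>1/3>(1+\tau)\Phi(B)$. A successful output must therefore contain a cycle.

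Every cycle lies in $B$, and the ball of radius $r$ around $v$ induces a tree. Every simple path between vertices of $B$ stays in $B$. Hence a successful algorithm sees a vertex of $B$ at distance exactly $r$ from $v$.

**The probability of seeing it.** Until this first happens, the execution can be coupled with an execution on the infinite cubic tree, with the two balls of radius $r$ identified. By symmetry of the random names and adjacency orders, the $j$-th vertex of depth $r$ seen in that tree is uniform among the $3\cdot2^{r-1}$ vertices of that depth, given that it exists.

At most $3\cdot2^{\lceil r/L\rceil}$ of these vertices correspond to vertices of $B$. So the success probability is at most $Q\cdot2^{2-3r/4}$. Success with probability $1/2$ requires
$$Q\ge2^{3r/4-3}=2^{\Omega(L\log n)}=k^{\Omega(1/\tau)}.\qquad\blacksquare$$

## 6. Proof of Theorem 4

### 6.1 Part (a)

We use the cut form of Räcke's theorem [12]. For an $n$-vertex weighted graph, one can compute in polynomial time a distribution on polynomially many weighted trees whose leaves are the vertices. For every vertex set $X$, the cheapest tree cut separating $X$ from the other leaves costs at least $\partial X$ in every tree, and $O(\log n)\,\partial X$ in expectation.

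Run Theorem 1 with $\tau=1$. It gives a set $R$ of volume $\operatorname{poly}(k)$ that contains a set $T$ with $\operatorname{vol}T\le k$ and $\Phi(T)\le2\phi$. Contract $V\setminus R$ to one vertex and compute Räcke's trees.

For each tree and each integer $1\le j\le k$, find the cheapest leaf set $X\subseteq R$ of volume exactly $j$, if one exists. This is a dynamic program whose state at a tree node is the node's side of the cut and the selected volume below it. Output the candidate with least $\Phi$.

For $j=\operatorname{vol}T$, some tree yields a candidate with boundary $O(\log k)\,\partial T$. This proves (a).

### 6.2 Part (b)

We use the vertex-weighted form of the Arora–Rao–Vazirani theorem [21]. Given $P\subseteq V$, in randomized time $\operatorname{poly}(\operatorname{vol}P)$ one can find a set $W$ that approximates
$$\min_{\emptyset\ne W\subsetneq P}\frac{e(W,P\setminus W)}{\min\{\operatorname{vol}W,\operatorname{vol}(P\setminus W)\}}\tag{12}$$
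within a factor $O(\sqrt{\log\operatorname{vol}P})$, with high probability.

Put $b=\operatorname{vol}B$, $\ell=\partial B=\phi b$, and $\gamma=1/\lceil4/\psi\rceil\in[\psi/5,\psi/4]$. Take $C$ large enough that $\psi\ge48\phi$.

**Regularized cuts.** For $W\subseteq P$, let $\operatorname{Reg}(P,W)$ be a set $X\subseteq P$ minimizing
$$e(X,P\setminus X)+\gamma\operatorname{vol}(X\triangle W).$$
This is a minimum cut problem of the kind used in local flow improvement [8]. Moving a subset across the cut cannot lower the objective. So either side $Y\in\{X,P\setminus X\}$ satisfies
$$e(T,P\setminus Y)\le e(T,Y\setminus T)+\gamma\operatorname{vol}T\qquad\text{for all }T\subseteq Y.\tag{13}$$

The next lemma shows that one small set absorbs all the damage that such cuts can do to $B$.

**Lemma 11.** There is a set $D\subseteq B$ with $\operatorname{vol}D\le8\ell/\psi\le b/6$ and the following property. If $P\supseteq B\setminus D$, and $Y\subseteq P$ satisfies (13) and $\operatorname{vol}(Y\cap B)\le b/2$, then $Y\cap B\subseteq D$.

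*Proof.* For $T\subseteq B$, let
$$\Delta(T)=e(T,B\setminus T)-e(T,V\setminus B)-\gamma\operatorname{vol}T.$$
On subsets of $B$, the quantities $\operatorname{vol}$ and $\operatorname{vol}_B$ differ by at most $\ell$. So if $\operatorname{vol}T\le2b/3$, internal conductance gives $e(T,B\setminus T)\ge\frac\psi2\operatorname{vol}T-\ell$. Consequently $\Delta(T)\ge\frac\psi4\operatorname{vol}T-2\ell$.

Among the subsets of $B$ of volume at most $2b/3$, let $D$ be a minimizer of $\Delta$ of largest volume. Since $\Delta(D)\le\Delta(\emptyset)=0$, we have $\operatorname{vol}D\le8\ell/\psi$.

Given $P$ and $Y$, put $T=(Y\cap B)\setminus D$. Then $B\setminus(D\cup T)\subseteq P\setminus Y$ and $Y\setminus T\subseteq D\cup(V\setminus B)$. By (13),
$$\Delta(D\cup T)-\Delta(D)=e(T,B\setminus(D\cup T))-e(T,D)-e(T,V\setminus B)-\gamma\operatorname{vol}T\le0 .$$
Also $\operatorname{vol}(D\cup T)\le b/6+b/2=2b/3$. The choice of $D$ forces $T=\emptyset$. $\square$

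**The algorithm.**

1. Compute $R$ by Theorem 1, with conductance parameter $\psi/20$ and $\tau=1$.
2. Set $P=\operatorname{Reg}(V,R)$. If $v\notin P$, stop.
3. If $|P|>1$, approximate (12). If the set $W$ found has ratio less than $\gamma$, split $P$ along $\operatorname{Reg}(P,W)$, keep the side containing $v$, and repeat this step. Otherwise output $P$.

**Running time.** Since $\psi\ge1/k$, we have $\operatorname{vol}R\le\operatorname{poly}(k)$.

For step 2, give each $x\in R$ a source arc of capacity $d(x)$, each $x\notin R$ a sink arc of capacity $d(x)$, and each edge the integer capacity $1/\gamma$. At most $\operatorname{vol}R$ augmentations are needed. Stop each search at the first vertex with an unsaturated sink arc. A search then scans only $R$ and the saturated vertices, which have total volume at most $2\operatorname{vol}R$. The last search gives $P$. So step 2 is local, and $\operatorname{vol}P\le2\operatorname{vol}R$.

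In step 3, the set $W$ has a smaller objective value than both $\emptyset$ and $P$. Every split is therefore proper, and there are at most $\operatorname{poly}(k)$ rounds.

**Good seeds.** By Lemma 5, $B$ contains a $(\psi/20)$-core $S$ with $\operatorname{vol}(B\setminus S)\le20\ell/\psi$. Let $v\in S\setminus D$. This excludes at most a $28\phi/\psi$ fraction of $B$.

**The explored set covers most of $B$.** Theorem 1 gives $T\subseteq B\cap R$ with $\Phi(T)\le\psi/10$. If $\operatorname{vol}_BT\le\operatorname{vol}_B(B\setminus T)$, then
$$\partial T\ge\psi\operatorname{vol}_BT+e(T,V\setminus B)\ge\psi\operatorname{vol}T,$$
which is false. Hence $\psi\operatorname{vol}_B(B\setminus T)\le\partial T\le\psi b/10$, and so $\operatorname{vol}(B\setminus R)\le b/10+\ell$.

**The set $B\setminus D$ is never discarded.** Compare $P=\operatorname{Reg}(V,R)$ with $P\cup B$. Optimality gives
$$0\le\ell+\gamma\bigl(2\operatorname{vol}(B\setminus R)-\operatorname{vol}(B\setminus P)\bigr).$$
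Thus $\operatorname{vol}(B\setminus P)\le b/5+7\ell/\psi<b/2$. Lemma 11, applied to the side $V\setminus P$ of $V$, shows that $B\setminus D\subseteq P$. In particular $v\in P$.

In each later split, one side contains at most half of the volume of $B$. By Lemma 11 that side misses $B\setminus D$. The other side contains all of $B\setminus D$, including $v$, and is kept. So the output satisfies
$$\operatorname{vol}(B\setminus P)\le\operatorname{vol}D\le8(\phi/\psi)\,b.$$

**Little else remains.** If the output $P$ is contained in $B$, we are done. Otherwise, at termination the minimum in (12) is at least $\gamma/\rho$ for some $\rho=O(\sqrt{\log k})$. Taking $W=P\cap B$ gives
$$\min\{\operatorname{vol}(P\cap B),\operatorname{vol}(P\setminus B)\}\le\rho\ell/\gamma\le5\rho(\phi/\psi)\,b.$$
For large $C$ the right side is less than $b/2$, whereas $\operatorname{vol}(P\cap B)\ge5b/6$. So the bound applies to $\operatorname{vol}(P\setminus B)$. This proves (b). $\blacksquare$
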